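# Infinitely many closed geodesics for Lipschitz metrics on the two-sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Lipschitz Riemannian metric on the two-sphere has infinitely many prime closed geodesics, and that their number grows faster than linearly with the length. For $C^1$ metrics they are classical solutions of the geodesic equation, and in general they are solutions in the sense of Filippov. This extends the theorem of Bangert and Franks to metrics which need have neither a geodesic flow nor Jacobi fields. When geodesics are determined by their initial velocity, as for $C^{1,1}$ metrics and $C^2$ surfaces in space, the closed geodesics have distinct images. The proof combines a degree argument with estimates for curve shortening which involve the size of the connection but not the curvature. It does not use the smooth theorem.

**Contents**

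1. Introduction and results
2. Proofs I: A barrier around a simple closed geodesic
3. Proofs II: A degree argument

## 1 Introduction and results

Let $g$ be a Riemannian metric on $S^2$ whose coefficients in smooth charts are locally Lipschitz. Its Christoffel symbols $\Gamma$ are defined almost everywhere and are locally bounded. If $g$ is $C^1$, the geodesic equation
$$\ddot x=-\Gamma(x)(\dot x,\dot x)\tag{1}$$
has its classical meaning. In general we read it in the sense of Filippov [17, 21]. Let $\mathcal F_\epsilon(x,v)$ be the closed convex hull of the essential range of $y\mapsto\Gamma(y)(v,v)$ on the ball $B(x,\epsilon)$.

**Definition 1.** A *geodesic* is a $C^{1,1}$ curve of unit speed which in every chart satisfies $-\ddot x\in\bigcap_{\epsilon>0}\mathcal F_\epsilon(x,\dot x)$ almost everywhere. A *closed geodesic* is a periodic geodesic together with a period, its length. It is *prime* if this period is minimal. We denote by $N(\ell)\in\mathbb N\cup\{\infty\}$ the number of prime closed geodesics of length at most $\ell$, up to translation and reversal of the parameter.

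For $g\in C^1$ the geodesics are exactly the unit speed $C^2$ solutions of (1). Already in this case they may branch, and they need not minimize length locally [12, 13].

### 1.1 Closed geodesics in low regularity

On a closed surface with infinite fundamental group, closed geodesics are found by minimization. The projective plane is covered by the sphere. The sphere is therefore the essential case of the closed geodesic problem in dimension two.

Bangert [7] and Franks [10] proved that every smooth metric on $S^2$ has infinitely many closed geodesics. Hingston [14] showed that $N(\ell)$ grows at least like $\ell/\log\ell$, and Albach [1] improved this to $\ell^{2-o(1)}$. The theorem was extended to smooth reversible Finsler metrics in [9]. Recent preprints treat smooth metrics on spheres and other rank one symmetric spaces of higher dimension [8, 20].

The known proofs use the smoothness. Franks' theorem applies to a return map, which needs uniqueness for (1). Bangert's argument uses conjugate points. The alternative route through the results of Hingston and Angenent [5, 14, 15], described in the appendix of [19], separates cases according to the rotation number of the Jacobi equation. Nor does the theorem pass to limits by itself. Under approximation of the metric, the lengths of closed geodesics may diverge, and different closed geodesics may converge to iterates of a single one. To our knowledge the problem has been open for Lipschitz and $C^1$ metrics, and we know of no treatment of $C^{1,1}$ metrics.

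We shall prove:

**Theorem 1.** *Every Lipschitz Riemannian metric on $S^2$ has infinitely many prime closed geodesics. Moreover, $N(\ell)/\ell\to\infty$ as $\ell\to\infty$.*

**Corollary 1.** *If geodesics are determined by their initial velocity, the closed geodesics counted by $N$ have pairwise distinct images. This holds for $C^{1,1}$ metrics on $S^2$, and for closed $C^2$ surfaces of genus zero in $\mathbb R^3$. For $C^{1,1}$ metrics they are also locally length minimizing.*

**Remark 1.** The function $N$ counts periodic solutions. If closed geodesics branch from one another, different ones can have the same image, and in that case we make no claim on the number of images. For smooth metrics our growth rate is stronger than Hingston's and weaker than Albach's.

### 1.2 Geodesics winding around a simple one

The bundle of oriented tangent directions of $S^2$ is $\mathbb{RP}^3$. A closed $C^1$ immersed curve $c$ has an *opposite tangency* if it passes twice through a point with opposite directions. If it has none, the directions of $\dot c$ and $-\dot c$ trace two disjoint loops in $\mathbb{RP}^3$. Their linking number lies in $\frac12\mathbb Z$. Let $\lambda(c)$ be twice its absolute value. This is a variant of Arnold's invariant $J^-$ [6].

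The integer $\lambda$ is locally constant in the $C^1$ topology and invariant under $C^1$ diffeomorphisms. It is multiplied by $m^2$ when $c$ is traversed $m$ times. For a great circle the two loops are disjoint projective lines, so $\lambda=1$.

**Definition 2.** The metric $g$ is *tame* if

- (T1) $N(\ell)<\infty$ for every $\ell$;
- (T2) two periodic geodesics with the same position and velocity at time $0$ coincide.

Under (T2), two different prime closed geodesics meet only transversally, and a prime closed geodesic has only transverse self-intersections. In particular there are no opposite tangencies: one would give $\sigma(s_0-s)=\sigma(s)$ for all $s$, hence $\dot\sigma(s_0/2)=0$.

Theorem 1 is easy for metrics which are not tame. For tame metrics we prove a more precise statement.

**Theorem 2.** *Let $g$ be a tame Lipschitz metric on $S^2$. There are a simple closed geodesic $\gamma$ of length $W$ and constants $\delta,C>0$ with the following property. For every integer $k\ge1$, and every sufficiently large $q$ coprime to $k$, there is a prime closed geodesic $\sigma$ which meets $\gamma$ transversally exactly $2(q-k)$ times and satisfies*
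$$\lambda(\sigma)=q^2,\qquad qW+2\delta\le L(\sigma)\le Cq .$$

We work with smooth approximations of $g$. We obtain $\gamma$ from a shortest curve on the boundary of a basin of attraction of curve shortening. From this boundary we build a set of curves, of finite codimension, which wind $q$ times along $\gamma$. A degree argument shows that solutions of the flow reach the edge of this set at arbitrarily late times. They cannot do so if their length has already dropped close to $qW$, and this keeps the limit away from the iterates of $\gamma$.

Several ingredients come from earlier work. The use of intersection numbers and small loops, and the comparison with the round metric, are due to Angenent [5]. The estimate for many pieces with slowly moving endpoints is modelled on Hingston's arguments [14, 15]. That the boundary of a basin is unordered is a familiar principle for monotone semiflows [22]. The slope estimate uses Kruzhkov's doubling of variables [16].

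### 1.3 Preliminaries on curve shortening

Fix a smooth metric on $S^2$. A smooth closed immersed curve $c_0$ generates a maximal solution $c_t$, $0\le t<t^*$, of $\partial_tc=\kappa\nu$, where $\kappa\nu$ is the curvature vector. We use four published facts.

**(F1)** The flow is continuous, in the smooth topology, on its open domain of definition [4]. The length element satisfies $\partial_t\,ds=-\kappa^2ds$.

**(F2)** Embedded curves stay embedded, and shrink to a point if $t^*<\infty$ [11]. So the flow acts on closed discs with smooth boundary. If $\Omega\subsetneq\Omega'$, then $\Omega_t\subset\operatorname{int}\Omega'_t$ for $t>0$ while both exist, by the strong maximum principle.

**(F3)** Let $n_1(c)$ be the number of parameters at which $c$ meets a given simple closed geodesic. Let $n_2(c)$ be the number of unordered pairs of distinct parameters with the same image. Each of these numbers, if finite for $c_0$, is non-increasing in $t$. If a tangency of the corresponding kind occurs at a time $t>0$, the number at time $t$ is smaller than at all earlier times [3, 4].

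For a curve with transverse self-intersections, a *$\rho$-loop* is a closed sub-arc which bounds an immersed disc of area less than $\rho$, with a convex corner at the double point. Having a $\rho$-loop is an open condition.

**(F4)** For all sufficiently small $\rho>0$, the following holds for solutions without self-tangencies. A $\rho$-loop present at one time persists at later times. If $t^*<\infty$, then either the length tends to zero or $c_t$ has a $\rho$-loop for $t$ close to $t^*$. See [5, Lemmas 5.3, 5.4] and [2, §2.1].

The next estimate does not depend on the metric.

**Lemma 1.** *Suppose that a solution loses at most $\eta$ of its length during $[0,\tau]$, and that $L(c_0)\ge2\eta>0$. Then each point of the curve moves by at most $\sqrt\tau+4\eta$ during this interval.*

*Proof.* For a parameter $\theta$ put $E(\theta)=\int_0^\tau\kappa^2dt$. By (F1) the loss of length is $\int(1-e^{-E})\,ds_0$. Hence the set $\{E>1\}$ has initial length less than $2\eta$. So every point is joined to a point with $E\le1$ by an arc of length at most $2\eta$. The latter point moves by at most $\int_0^\tau|\kappa|dt\le\sqrt\tau$, and the arc does not get longer. ∎

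We now return to the Lipschitz metric $g$. Define $g_i$ by averaging $R^*g$, $R\in SO(3)$, against smooth probability densities whose supports shrink to the identity. The $g_i$ are smooth, uniformly Lipschitz, and converge uniformly to $g$.

In a chart, the first derivatives of $R^*g$ at $x$ differ from those of $g$ at $Rx$ by $o(1)$ as $R$ tends to the identity. Hence the Christoffel symbols $\Gamma_i(x)$ differ by $o(1)$, locally uniformly, from an average of $\Gamma$ over a ball of radius $o(1)$ about $x$.

**Lemma 2.** *(a) The closed curves with $\int\kappa^2ds\le1$ for some $g_i$, parametrized by arc length, have uniformly $\frac12$-Hölder velocity. In particular their lengths are bounded away from zero.*

*(b) Let $c_n$ be closed curves of bounded length with $\int\kappa^2ds\to0$ for metrics $g_{i_n}$, $i_n\to\infty$. Then a subsequence converges in $C^1$ to a closed geodesic of $g$. The analogous statement holds for a fixed smooth metric.*

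*Proof.* In a chart $\ddot c=-\Gamma_i(c)(\dot c,\dot c)+\kappa\nu$, and the $\Gamma_i$ are uniformly bounded. This gives (a).

In (b) it gives a subsequence converging in $C^1$, and weakly in $H^2$, to a closed unit speed curve $c$. Fix $\epsilon>0$. The distance from $-\ddot c_n(s)$ to the convex set $\mathcal F_\epsilon(c(s),\dot c(s))$ tends to zero in $L^2$. By Mazur's lemma $-\ddot c(s)$ belongs to this set for almost every $s$. ∎

## 2 Proofs I: A barrier around a simple closed geodesic

Until Section 3.4 the metric $g$ is tame.

### 2.1 The boundary of a basin

Fix $i$, and let $K$ be the curvature of $g_i$. Choose $a>0$, less than half the total area, with $a\max|K|\le\pi$. By Gauss–Bonnet the area of a disc evolves by
$$\frac{d}{dt}|\Omega_t|=-2\pi+\int_{\Omega_t}K .$$
So the inequality $|\Omega_t|<a$ persists once it holds.

Let $\mathcal U$ be the set of smooth discs whose area is less than $a$ at some time. Let $\mathcal U'$ be the set of those whose complement has area less than $a$ at some time. These sets are open and disjoint, and $\Omega\in\mathcal U$ if and only if $\Omega_t\in\mathcal U$. By (F2), every disc with $t^*<\infty$ lies in $\mathcal U\cup\mathcal U'$.

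Put $\mathcal B_i=\overline{\mathcal U}\setminus\mathcal U$. The flow of a disc in $\mathcal B_i$ exists for all time and stays in $\mathcal B_i$. Moreover,
$$\Omega\subsetneq\Omega',\quad\Omega'\in\overline{\mathcal U}\quad\Longrightarrow\quad\Omega\in\mathcal U .\tag{2}$$
Indeed, by (F1) and (F2), for small $t>0$ the disc $\Omega_t$ lies inside some $\Omega''\in\mathcal U$. It stays inside while both evolve. If it survives until $\Omega''$ has area less than $a$, it lies in $\mathcal U$. If not, it lies in $\mathcal U\cup\mathcal U'$, and it cannot lie in $\mathcal U'$ because then $\Omega''$ would too.

Let $W_i=\inf\{L(\partial\Omega):\Omega\in\mathcal B_i\}$. The caps bounded by the parallels form a path from $\mathcal U$ to $\mathcal U'$. This path meets $\mathcal B_i$, so the $W_i$ are uniformly bounded.

**Lemma 3.** *Some disc in $\mathcal B_i$ is bounded by a simple closed $g_i$-geodesic $\gamma_i$ of length $W_i$.*

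*Proof.* Take a minimizing sequence $\Omega_n$. After flowing each disc for a suitable time in $[0,1]$, we may assume that $\int\kappa^2ds\to0$ on the boundaries. A subsequence of the boundaries converges in $C^1$ to a closed geodesic $\gamma_i$ of length $W_i$. A $C^1$ limit of simple closed curves on the sphere has no transverse self-intersection and is not a multiple cover of a simple curve. Thus $\gamma_i$ is simple.

Pass to a further subsequence so that $\Omega_n$ converges to one of the discs $\Omega$ bounded by $\gamma_i$. Let $\Omega^{\pm\epsilon}$ be its outer and inner parallel discs. For large $n$ we have $\Omega^{-\epsilon}\subsetneq\Omega_n\subsetneq\Omega^{+\epsilon}$. By (2), $\Omega^{-\epsilon}\in\mathcal U$ and $\Omega^{+\epsilon}\notin\mathcal U$. Letting $\epsilon\to0$ gives $\Omega\in\mathcal B_i$. ∎

By Lemma 2 we may assume that $\gamma_i$ converges in $C^1$ to a closed geodesic $\gamma$ of $g$, of length $W=\lim W_i>0$. By (T2) and the argument just given, $\gamma$ is simple.

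### 2.2 Coordinates and a monotone function

We parametrize the sphere minus its poles by
$$(x,y)\in\mathbb R/\mathbb Z\times\mathbb R\ \longmapsto\ (\cos2\pi x,\ \sin 2\pi x,\ y)/\sqrt{1+y^2}.$$
After a smooth diffeomorphism of $S^2$, the curve $\gamma$ is a graph $y=w(x)$. For large $i$ the $\gamma_i$ are then graphs of smooth functions $w_i$. These converge to $w$ in $C^1$, and they are bounded in $C^2$ by the geodesic equation.

Fix a smooth compactly supported function $\zeta$ with $\zeta(0)=1$ and $|\zeta'(y)w_i(x)|\le\frac12$ for all $i,x,y$. The diffeomorphisms $(x,y)\mapsto(x,y+\zeta(y)w_i(x))$ are bounded in $C^2$ and converge in $C^1$ to a $C^1$ diffeomorphism. We pull back $g_i$ by the former and the closed geodesics of $g$ by the latter, keeping the notation.

The $g_i$ remain smooth, uniformly Lipschitz and uniformly positive definite, and Lemma 2 remains valid. Now $\gamma_i$ and $\gamma$ are the equator. After passing to a subsequence, and reflecting if necessary, the southern hemisphere belongs to every $\mathcal B_i$.

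For a smooth $1$-periodic function $v$, let $\Omega(v)$ be the disc to the south of its graph. By (2), $\Omega(v-\mu)$ lies in $\mathcal U$ for $\mu>\max v$, and outside $\overline{\mathcal U}$ for $\mu<\min v$. Hence it lies in $\mathcal B_i$ for some $\mu\in\mathbb R$, which is unique by (2). We denote this number by $\psi_i(v)$.

We have $\psi_i(0)=0$ and $\psi_i(v+\mu)=\psi_i(v)+\mu$. By (2) again,
$$v\le\tilde v,\quad v\ne\tilde v\quad\Longrightarrow\quad\psi_i(v)<\psi_i(\tilde v).\tag{3}$$
In particular $\psi_i$ is $1$-Lipschitz for the supremum norm. Writing $L(v)$ for the $g_i$-length of the graph,
$$\psi_i(v)=0\quad\Longrightarrow\quad L(v)\ge W_i .\tag{4}$$

A *$q$-graph* is a closed curve which, up to reparametrization, has the form $x\mapsto(x \bmod 1,u(x))$ with $u\colon\mathbb R/q\mathbb Z\to\mathbb R$ smooth. The curve determines $u$ up to integer translations of $x$. Scaling $u$ to zero creates no opposite tangency, so every $q$-graph has $\lambda=q^2$.

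### 2.3 Two estimates independent of the curvature

For graphs, with $X=\partial_x+u_x\partial_y$, the flow reads
$$u_t=\frac{u_{xx}+F_i(x,u,u_x)}{g_i(X,X)},\qquad F_i=\Gamma_i^y(X,X)-u_x\Gamma_i^x(X,X).\tag{5}$$
Choose $\Lambda>0$ such that $|F_i|\le\Lambda$ for all $i$ whenever $|u|,|u_x|\le1$. Then fix $r\in(0,\frac12]$ so small that:

- (R1) every closed geodesic of $g$ of length $W$ contained in $\{|y|\le r\}$ lies in the equator;
- (R2) every closed curve in $\{|y|\le2r\}$ with $\int\kappa^2ds\le1$ for some $g_i$ is the graph of a periodic function of slope at most $\frac14$;
- (R3) $4r<3/(64\Lambda)$.

Condition (R1) can be met by (T1). For (R2), suppose that $|\dot y|=\alpha$ at some point of such a curve. By Lemma 2(a), $|\dot y|\ge\alpha/2$ on an interval of length comparable to $\alpha^2$. Hence $\alpha^3=O(r)$.

**Lemma 4.** *For each $\alpha\in(0,r]$ there is $\omega(\alpha)>0$ such that, for all large $i$,*
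$$\psi_i(v)=0,\quad\alpha\le\max|v|\le r\quad\Longrightarrow\quad L(v)\ge W_i+\omega(\alpha).$$

*Proof.* Otherwise there are $i_n\to\infty$ and such functions $v_n$ with $L(v_n)\le W_{i_n}+\eta_n$, where $0<\eta_n\to0$. The flow of $\Omega(v_n)$ stays in $\mathcal B_{i_n}$, so its boundary loses at most $\eta_n$ of length. Hence $\int\kappa^2ds\le\sqrt{\eta_n}$ at some time $t_n\le\sqrt{\eta_n}$.

By Lemma 1 the displacement up to time $t_n$ tends to zero. Lemma 2 gives a closed geodesic of $g$ of length $W$ with $\alpha\le\max|y|\le r$. This contradicts (R1). ∎

**Lemma 5.** *There is $\tau\in(0,1)$, independent of $i$ and $q$, with the following property. Let $c_t$, $T-\tau\le t\le T$, be a solution for $g_i$. If $c_T$ is a $q$-graph with $\max|u|\le r$ and $\max|u_x|=1$, then*
$$L(c_{T-\tau})>L(c_T)+\tau .$$

*Proof.* Choose $\tau$ so that, for all $i$, $\sqrt\tau+4\tau$ is less than the distance from $\{|y|\le r\}$ to $\{|y|\ge2r\}$, and $2\tau$ is less than the length of any closed graph in $\{|y|\le r\}$.

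Suppose that the loss of length is at most $\tau$. Lemma 1, applied on each interval $[t,T]$, shows that all the curves lie in $\{|y|\le2r\}$. At some time $t_0\in[T-\tau,T]$ we have $\int\kappa^2ds\le1$. By (R2), $c_{t_0}$ is a graph of slope at most $\frac14$.

Let the solution be a graph on $[t_0,t_1]$. Put $d_0=1/(8\Lambda)$ and $\varphi(d)=d/2-\Lambda d^2$, and consider
$$\Theta(x,x',t)=u(x,t)-u(x',t)-\varphi(|x-x'|),\qquad|x-x'|\le d_0 .$$
Since $\varphi(d)\ge3d/8$ on $[0,d_0]$, we have $\Theta\le0$ at $t=t_0$. We also have $\Theta=0$ for $x=x'$, and $\Theta<0$ for $|x-x'|=d_0$ by (R3).

At a positive maximum of $\Theta$ we would therefore have $\Theta_t\ge0$ and
$$|u_x(x)|=|u_x(x')|=\varphi'\le\tfrac12,\qquad u_{xx}(x)\le-2\Lambda,\qquad u_{xx}(x')\ge2\Lambda .$$
Then (5) gives $u_t(x)<0<u_t(x')$, a contradiction. So $\Theta\le0$, and $|u_x|\le\varphi'(0)=\frac12$.

By continuity the solution remains a graph of slope at most $\frac12$ up to time $T$. This contradicts $\max|u_x|=1$. ∎

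From now on
$$\delta=\tfrac14\min\{\tau,\ \omega(r/2)\},\qquad\|u\|=\max\{r^{-1}\max|u|,\ \max|u_x|\}.$$

### 2.4 Cutting a long graph into short ones

Let $k\ge1$, let $q>2k$ be coprime to $k$, and put $p=q-k$. Denote by $\mathcal T_m$ the space of real trigonometric polynomials of period $q$ and degree at most $m$. Its dimension is $2m+1$, and its non-zero elements have at most $2m$ zeros in a period. Let $V\subset\mathbb R^{\mathbb Z/q\mathbb Z}$ consist of the restrictions of $\mathcal T_k$ to the integers. Then $\dim V=2k+1$.

Take $\epsilon\in(0,\frac14)$, to be fixed in Lemma 7. Let $\chi\colon[0,1]\to[0,1]$ be smooth, zero near $0$ and $1$, equal to one on $[\epsilon,1-\epsilon]$, and monotone on the two remaining intervals. For a smooth $q$-periodic function $u$ and $j\in\mathbb Z/q\mathbb Z$, put
$$z_j=u(j),\qquad v_j(x)=\chi(x)u(j+x)+(1-\chi(x))z_j\quad(0\le x\le1).$$
Each $v_j$ extends to a smooth $1$-periodic function and depends linearly on $u$. Define
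$$\Psi(u)=\big(z\bmod V,\ \psi_i(v_0),\dots,\psi_i(v_{q-1})\big).$$
The target has dimension $(q-2k-1)+q=2p-1$. An integer translation of $u$ changes $\Psi(u)$ by a linear automorphism of the target. So the equation $\Psi(u)=0$ is a condition on the $q$-graph.

**Lemma 6.** *If $\Psi(u)=0$, then $u$ and the functions $u(\cdot+m)-u$, $0<m<q$, each have at least $2p$ zeros in a period. Hence the graph of $u$ satisfies*
$$n_1\ge2p,\qquad n_2\ge p(q-1),$$
*where $n_1$ refers to the equator. The same holds if $\psi_i$ is replaced by any function which satisfies (3) and vanishes at $0$.*

*Proof.* Let $w$ be one of these functions. We may assume that it has finitely many zeros. Its values at the integers are those of some $P\in\mathcal T_k$.

Each function $v_j$ associated with $w$ is a difference of two zeros of $\psi_i$. By (3) it changes sign or vanishes identically. If $w$ were non-negative on $[j,j+1]$, then $v_j$ would be non-negative and not identically zero. The same argument applies to $-w$. Thus $w$ takes both signs in each interval $(j,j+1)$. It has at least one zero there, and at least two if $P(j)P(j+1)>0$.

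If $P=0$, the integers are zeros of $w$ as well, which gives $2q$ zeros. Otherwise let $P$ have $m_0$ integer zeros and $m_1$ other zeros, so that $m_0+m_1\le2k$. At most $2m_0+m_1$ indices satisfy $P(j)P(j+1)\le0$. The number of zeros of $w$ is therefore at least
$$m_0+2q-(2m_0+m_1)\ge2p .$$
Finally, $2n_2$ is the total number of zeros of the $q-1$ differences. ∎

**Lemma 7.** *Given $k$, let $q$ be sufficiently large. Then $\epsilon$ can be chosen so that the following holds for all large $i$. If $\Psi(u)=0$ and $\|u\|\le1$, then*
$$L(u)\ge qW_i-2\delta .$$
*If in addition $\max|u|=r$, then $L(u)\ge qW_i+2\delta$.*

*Proof.* Let $P\in\mathcal T_k$ interpolate $z$, and put $M=\max|P|$. Bernstein's inequality gives $|P'|\le2\pi kM/q$, so $\sum_j|z_{j+1}-z_j|\le2\pi kM$.

The functions $v_j$ and $u(j+\cdot)$ agree on $[\epsilon,1-\epsilon]$. On the rest of $[0,1]$ the total variation of $v_j$ is at most $4\epsilon+|z_{j+1}-z_j|$. Hence
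$$L(u)\ge\sum_jL(v_j)-C_1q\epsilon-C_1kM,\tag{6}$$
with $C_1$ independent of $i$, $k$, $q$ and $\epsilon$. Choose $\epsilon\le r/2$ with $C_1q\epsilon\le\delta$, and put $\alpha=\min\{r,\delta/(C_1k)\}$. For all $j$ we have $|v_j|\le r$, and $L(v_j)\ge W_i$ by (4).

Suppose first that $M\le\alpha$. Then (6) gives the first claim. If $\max|u|=r$, some $v_j$ has $\max|v_j|\ge r-\epsilon\ge r/2$. By Lemma 4 its length is at least $W_i+4\delta$, which gives the second claim.

Suppose now that $M>\alpha$. We have $|P|\ge M/2$ on an interval of length $q/(2\pi k)$. For $q\ge4\pi k$ it contains at least $q/(2\pi k)-1\ge1$ integers $j$. In particular $M\le2r\le1$. For these $j$ we have $|v_j(0)|\ge\alpha/2$. Lemma 4 and (6) yield
$$L(u)\ge qW_i+\Big(\frac q{2\pi k}-1\Big)\omega(\alpha/2)-\delta-C_1k .$$
As $\alpha$ does not depend on $q$, this exceeds $qW_i+2\delta$ for large $q$. ∎

## 3 Proofs II: A degree argument

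Fix $k$, $q$, $\epsilon$ as in Lemma 7, and a large index $i$. We use the flow $\phi_t$ of $g_i$ and the flow $\phi^0_t$ of the round metric. The equator is a geodesic for both metrics.

### 3.1 Lost curves

Consider one of the two metrics, and a number $\rho>0$ small enough for (F4). We call a curve *lost* if at least one of the following holds:

- (L1) $n_1<2p$;
- (L2) $n_2<p(q-1)$;
- (L3) its length is less than $\rho$;
- (L4) $n_2=p(q-1)$, its self-intersections are transverse, and it has a $\rho$-loop.

For $g_i$ we take $\rho$ smaller than the areas of the caps $\{y>r\}$ and $\{y<-r\}$, and than the length of any closed graph between them. For the round metric we take $\rho$ so small that every curve lost for the round metric is lost for $g_i$.

**Lemma 8.** *Statements (a) and (b) hold for each of the two metrics.*

*(a) A lost curve stays lost under the flow, and at some time it lies in the interior of the set of lost curves.*

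*(b) Let $c_0$ satisfy*
$$n_1\le2p,\qquad n_2\le p(q-1).\tag{7}$$
*If $c_T$ is not lost, then for $0<t\le T$ the curve $c_t$ has no self-tangency and meets the equator transversally exactly $2p$ times. If $t^*<\infty$, the solution becomes lost.*

*(c) A $q$-graph with $\Psi(u)=0$ and $\|u\|\le1$ is not lost for $g_i$.*

*Proof.* (a) Conditions (L1)–(L3) persist by (F1) and (F3). By (F4), condition (L4) persists until the first self-tangency, and from then on (L2) holds. Conditions (L3) and (L4) are open. Under (L1) or (L2), the intersections being counted are transverse at all but finitely many times, by (F3). When they are transverse, the condition holds for nearby curves too.

(b) If $c_T$ is not lost, equality holds in (7) throughout $[0,T]$. So (F3) excludes tangencies at positive times. The last claim now follows from (F4).

(c) Lemma 6 excludes (L1) and (L2), and the choice of $\rho$ excludes (L3). A closed sub-arc of the graph winds a non-zero number of times around the strip $\{|y|\le r\}$. Any disc bounding it therefore covers one of the two caps. This excludes (L4). ∎

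### 3.2 Reaching the edge of the barrier

**Proposition 1.** *For every $T>0$ there is a solution $c_t$, $0\le t\le T$, for $g_i$ such that:*

1. *$L(c_0)\le Cq$, with $C$ independent of $i$, $k$, $q$ and $T$;*
2. *for $t>0$ the curve $c_t$ has no self-tangency, satisfies $\lambda(c_t)=q^2$, and meets the equator transversally exactly $2p$ times;*
3. *$c_T$ is a $q$-graph with $\Psi(u)=0$ and $\|u\|=1$.*

*Proof.* *Step 1: the initial family.* Consider the closed hemisphere of dimension $2p-1$
$$H=\big\{f=b\sin(2\pi px/q)+f_0:\ b\ge0,\ f_0\in\mathcal T_{p-1},\ \|f\|_{L^2}=1\big\}.$$
For $\mu>0$ let $c^f$ be the $q$-graph of $\mu f$.

If $f\in\partial H$, then $b=0$ and $c^f$ is lost by (L1). If $b>0$, then $f$ and all the differences $f(\cdot+m)-f$, $0<m<q$, are non-zero elements of $\mathcal T_p$, because $p$ and $q$ are coprime. So $c^f$ satisfies (7).

The round length of $c^f$ is
$$2\pi q+\frac{\mu^2}{4\pi}\int_0^q\big(f_x^2-4\pi^2f^2\big)\,dx+O(\mu^4).$$
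Since $p<q$, the integral is negative, uniformly on $H$. Fix $\mu$ so small that all these lengths are less than $2\pi q$. We also require that $\phi_t(c^f)$ exist and be a $q$-graph with $\|u\|<1$ for all $f\in H$ and $t\le T$. This is possible by (F1), since the $q$-fold equator is stationary.

*Step 2: the round flow loses the whole family.* Suppose that $\phi^0_t(c^f)$ is never lost. By Lemma 8(b) it exists for all time and has no self-tangency for $t>0$. So it keeps $\lambda=q^2$.

Along a sequence of times we have $\int\kappa^2ds\to0$, and a subsequence converges in $C^1$ to an $m$-fold great circle. Then $m^2=q^2$, so the limit has length $2\pi q$. This contradicts the choice of $\mu$.

By Lemma 8(a), each $f$ therefore has a neighborhood on which the round flow is defined and lost at a common time. For each $f$, the times at which the flow is defined and lost form an interval. A partition of unity gives a continuous function $\vartheta\colon H\to[0,\infty)$ such that $\phi^0_{\vartheta(f)}(c^f)$ is defined and lost for all $f$. These curves are lost for $g_i$ as well.

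*Step 3: a homotopy with compact zero set.* Put
$$\Xi(f,\beta)=\begin{cases}\phi_{\beta T}(c^f),&0\le\beta\le1,\\[2pt] \phi_T\big(\phi^0_{(\beta-1)\vartheta(f)}(c^f)\big),&1\le\beta\le2.\end{cases}$$
This map is defined and continuous on an open subset of $H\times[0,2]$ which contains $H\times[0,1]$. Let $Z$ be the set of points where $\Xi$ is defined and is a $q$-graph with $\Psi(u)=0$ and $\|u\|\le1$. By Lemma 8(a) and (c), $Z$ does not meet $\partial H\times[0,2]$ or $H\times\{2\}$.

We claim that $Z$ is closed. Let $(f,\beta)$ be a limit of points of $Z$. If $\Xi$ is defined there, the limit curve is an immersed $C^1$ limit of $q$-graphs with $\|u\|\le1$. It is thus such a graph, and $(f,\beta)\in Z$.

If $\Xi$ is not defined there, the corresponding $g_i$-solution has $t^*\le T$. It is either lost from the start or satisfies (7). By Lemma 8(a) and (b), it enters the interior of the set of lost curves before $t^*$. Nearby solutions do so too, and are still lost at time $T$ if they survive. This contradicts Lemma 8(c), and proves the claim.

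*Step 4: the degree at $\beta=0$.* We compute the degree modulo $2$ of $f\mapsto\Psi(\mu f)$ on $H$, with respect to the value $0$. Deform $\psi_i(v)$ linearly to the mean value $\int_0^1v\,dx$. All the intermediate functions satisfy (3) and vanish at $0$. By Lemma 6 no zero appears on $\partial H$.

At the end of the deformation $\Psi$ is a linear map $\Psi_0$. By Lemma 6 it is injective on $\mathcal T_{p-1}$, so it maps $\mathcal T_{p-1}$ isomorphically onto the target. Hence $\Psi_0$ has exactly one zero on $H$, and this zero is non-degenerate. The degree is $1$.

*Step 5: conclusion.* Let $G$ be the open subset of $(H\setminus\partial H)\times[0,2]$ on which $\Xi$ is a $q$-graph with $\|u\|<1$. The function $u$ is determined up to integer translations, which act linearly on $\Psi$. So $\Psi$ defines a continuous section of a vector bundle of rank $2p-1$ over $G$.

If $Z$ were contained in $G$, it would be the zero set of this section. Since $Z$ is compact, the number of zeros modulo $2$ would be the same at $\beta=0$ and at $\beta=2$. But it is $1$ at $\beta=0$ and $0$ at $\beta=2$. Hence some $(f,\beta)\in Z$ has $\|u\|=1$, and necessarily $\beta>1$.

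Let $c_0=\phi^0_{(\beta-1)\vartheta(f)}(c^f)$ and $c_t=\phi_t(c_0)$. Property 3 holds by construction. The round length of $c_0$ is less than $2\pi q$, which gives property 1.

The curve $c_T$ is not lost. Hence $c_0$ is lost neither for $g_i$ nor for the round metric. By Lemma 8(b), applied to both flows, no tangency occurs after the initial graph $c^f$. This gives property 2. ∎

### 3.3 Passage to the limit (Theorem 2)

Apply Proposition 1 with $T=i+1$. At time $T$ we have $\max|u|=r$ or $\max|u_x|=1$. In the first case Lemma 7 gives $L(c_T)\ge qW_i+2\delta$. In the second, Lemmas 5 and 7 give
$$L(c_{T-\tau})\ge qW_i-2\delta+\tau\ge qW_i+2\delta .$$
In both cases
$$qW_i+2\delta\le L(c_t)\le Cq\qquad(0\le t\le i).$$

Choose $t\in(0,i]$ at which $\int\kappa^2ds\le Cq/i$, and let $i\to\infty$. By Lemma 2, a subsequence of the chosen curves converges in $C^1$ to a closed geodesic $\sigma$ of $g$ with
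$$qW+2\delta\le L(\sigma)\le Cq .\tag{8}$$
By (T2), $\sigma$ has no opposite tangency, so $\lambda(\sigma)=q^2$.

Suppose that $\sigma$ is tangent to $\gamma$ somewhere. By (T2) it is then an $m$-fold cover of $\gamma$, in one of the two directions. Comparing the values of $\lambda$ gives $m=q$. Thus $L(\sigma)=qW$, contrary to (8).

So $\sigma$ is transverse to $\gamma$. Like the approximating curves, it meets $\gamma$ exactly $2p$ times.

Finally, let $\sigma$ be the $d$-fold iterate of a prime closed geodesic $\sigma_0$. Then $q^2=d^2\lambda(\sigma_0)$, so $d$ divides $q$. The curve $\sigma_0$ crosses $\gamma$ an even number of times, so $d$ divides $p$. Hence $d=1$, and Theorem 2 is proved. ∎

### 3.4 Counting (Theorem 1 and Corollary 1)

*Proof of Theorem 1.* If (T1) fails there is nothing to prove.

Suppose that (T2) fails, so that two different periodic geodesics have the same initial tangent vector $v$. Each of them is a periodic concatenation of arcs which start with $v$ and end at the first return to $v$. Since the geodesics differ, there are two different such arcs $A$ and $B$.

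Every periodic concatenation of $A$ and $B$ is a geodesic, and the returns to $v$ recover the word from the curve. The words $A^mB^n$, $m,n\ge1$, are primitive and pairwise different up to cyclic permutation. Reversal identifies at most two of the resulting curves. Hence $N(\ell)$ grows at least quadratically.

It remains to consider tame metrics. Different pairs $(k,q)$ in Theorem 2 give different geodesics, because $\lambda$ determines $q$ and the number of crossings then determines $k$. For prime $k$, the admissible values of $q$ have density $1-1/k\ge\frac12$. Using $m$ different primes $k$, we obtain
$$\liminf_{\ell\to\infty}\frac{N(\ell)}{\ell}\ge\frac m{2C}.$$
Since $m$ is arbitrary, the theorem follows. ∎

*Proof of Corollary 1.* Uniqueness implies (T2). Different prime closed geodesics then meet transversally, hence in finitely many points, so their images differ.

For $C^{1,1}$ metrics uniqueness follows from the Picard–Lindelöf theorem, and geodesics minimize length locally by [18, Theorem 6]. A closed $C^2$ surface of genus zero is $C^2$-diffeomorphic to $S^2$, so its induced metric is a $C^1$ metric on $S^2$. Uniqueness of its geodesics is a theorem of Hartman [12]. ∎
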